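\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\CAT}{{\sf CAT}}
\newcommand{\GCBA}{{\sf GCBA}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[The duality condition for CAT(0) spaces]{The duality condition for geodesically complete CAT(0) spaces without exceptional links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ballmann asked whether a group acting geometrically on a geodesically complete CAT(0) space satisfies the duality condition, that is, whether the geodesic flow is nonwandering modulo the group. We prove this in every dimension, unless an iterated space of directions has a component in one of two explicit families: bouquets of spherical suspensions, and certain bipartite graphs. The space may branch, have varying dimension and admit no triangulation. The proof replaces short pieces of an arbitrary geodesic by limits of generic geodesics and sums the errors. The two exceptional families are not treated.
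\end{abstract}

\maketitle

\section{Introduction}

The duality condition was introduced by Chen--Eberlein \cite{CE} as a substitute for Poincar\'e recurrence in nonpositive curvature. By a \emph{Hadamard space} we mean a proper, geodesically complete $\CAT(0)$ space $X$ with more than one point. Given a group $\Gamma$ of isometries, two points $\xi,\eta\in\partial X$ are \emph{dual} if $g_io\to\xi$ and $g_i^{-1}o\to\eta$ for some $g_i\in\Gamma$ and $o\in X$. The \emph{duality condition} requires the endpoints of every line to be dual. Equivalently, every line is nonwandering for the geodesic flow modulo $\Gamma$ \cite[Corollary III.1.4]{Bal}.

Ballmann asked whether every geometric, i.e.\ properly discontinuous and cocompact, action on a Hadamard space has this property \cite[Question III.1.6]{Bal}. This is the third of the three problems into which he divided rank rigidity for $\CAT(0)$ spaces; see the introduction of \cite{OR}. The answer is positive for Riemannian manifolds, thanks to the Liouville measure, for two-dimensional polyhedra by Ballmann--Brin \cite{BB95}, and in the presence of a rank one axis \cite[Proposition 3.6]{Ricks}. Stadler \cite{St22} proved rank rigidity without it for spaces with no $3$-flats. In the general results of Ontaneda--Ricks \cite{OR} and Stadler \cite[Theorem B]{St24} it remains a hypothesis. The difficulty is that geodesics branch. Already on a surface with a cone point, an open set of lines is invisible to the Liouville measure.

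The goal of this paper is to reduce Ballmann's question to two explicit types of singularities. A \emph{link} of $X$ is a connected component, with its length metric, of one of the iterated spaces of directions $\Sigma_xX$, $\Sigma_v\Sigma_xX,\dots$ A link is \emph{exceptional} if it is of one of the following forms.
\begin{enumerate}
\item[(E1)] It is obtained from two or more spherical suspensions by identifying their north poles.
\item[(E2)] It is a finite bipartite graph, with black and white vertices and with all edges of length $\pi/m$ for an odd $m\ge3$, which has diameter greater than $\pi$ and lies in the closed $\pi$-ball around each black vertex.
\end{enumerate}
An example of (E2) is the barycentric subdivision of the complete graph on four vertices, with $m=3$.

\begin{theorem}\label{thm:main}
Let $\Gamma$ act geometrically on a Hadamard space $X$ with no exceptional link. Then $\Gamma$ satisfies the duality condition. In particular:
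\begin{itemize}
\item[(i)] either $\Gamma$ has an axis that bounds no flat half-plane, or every line of $X$ lies in a flat plane;
\item[(ii)] either the geodesic flow has a dense orbit modulo $\Gamma$, or $X$ is a symmetric space, a Euclidean building or a nontrivial product.
\end{itemize}
\end{theorem}

Given the duality condition, (i) follows from \cite[Theorem III.3.4]{Bal} and the main theorem of \cite{OR}, and (ii) is \cite[Theorem B]{St24}. So the duality condition is what we have to prove.

An exceptional link has radius $\pi$ and diameter greater than $\pi$. A bouquet of dimension at least two has a disconnected space of directions of positive dimension at its base point. These two observations give criteria that are easy to check.

\begin{corollary}\label{cor:main}
Every geometric action on a Hadamard space $X$ satisfies the duality condition in each of the following cases.
\begin{itemize}
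\item[(a)] Every link of positive dimension has diameter $\pi$ or radius greater than $\pi$.
\item[(b)] All iterated spaces of directions of positive dimension are connected. Each one-dimensional link is a circle, or has diameter $\pi$, or contains a cycle whose length is not of the form $2\pi p/m$ with $p,m$ integers and $m$ odd.
\end{itemize}
\end{corollary}

Case (b) allows arbitrary curvature and singularities in codimension at least three, as long as the links there are connected. It also allows branching along hypersurfaces, and it includes every $\CAT(0)$ metric on a topological manifold \cite[Section 3]{LN22}.

We stress that we do not answer Ballmann's question in full. We expect the hypothesis on links to be unnecessary, but our argument does not remove it.

\subsection{Strategy of the proof}

For a closed invariant set $A\subset\partial X$, we follow the extreme slopes of the Busemann functions $b_\xi$, $\xi\in A$, along a geodesic. They are monotone by convexity, and we call the geodesic \emph{steady} if they are constant. The duality condition follows once all lines are steady. In the smooth case these slopes are the first integrals used by Eberlein \cite{Eb}; see also \cite[Chapter IV]{Bal}.

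We first show that every direction is tangent to some steady line. This rests on the structure theory of Lytchak--Nagano \cite{LN19} and on comparing the Liouville measure with a symmetric measure on pairs of points, an idea used for Alexandrov spaces in \cite{KLP}.

The passage from some lines to all lines is modelled on the proof of the Sobolev-to-Lipschitz property by Caputo--Cavallucci--Ikonen \cite{CCI}. They replace the pieces of a geodesic, at scales where the logarithmic map is almost isometric, by geodesics in regular directions, and they add up the errors. We do the same with steady lines in the role of regular directions. Since we control slopes rather than lengths, the errors must be measured against the total branching along the geodesic, which turns out to be finite. The outcome is that the slopes can only change by jumps.

Finally, an induction on tangent cones locates a jump in a single link, and we classify the links where this can happen. Here we use the quotient by iterated antipodes introduced by Lytchak \cite{Ly}.

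The following example shows why exceptional links are beyond this local method. Glue two Euclidean planes along a ray with endpoint $\xi$ at infinity, and let $A=\{\xi\}$. Then $b_\xi$ is linear on each plane, so the example has all the local properties that we extract from the group action. Nevertheless, the two rays opposite to the common one form a line along which $b_\xi=|t|$. The link at its midpoint is a bouquet of two circles.

\section{Preliminaries}

Let $Y$ be a Hadamard space; see \cite{BH} for background. We write $\Sigma_x$ and $T_x=C(\Sigma_x)$ for the space of directions and the tangent cone at $x$. We put $\langle u,v\rangle=|u||v|\cos\angle(u,v)$. The maps $\log_x\colon Y\to T_x$ and $\log_x\colon\partial Y\to\Sigma_x$ are continuous and onto, and the first is $1$-Lipschitz. Directions at angle $\pi$ are \emph{antipodes}. The forward and backward directions of a unit speed geodesic $\gamma$ are $\gamma^\pm(t)$. A point $x$ is \emph{Euclidean} if $T_x$ is a Euclidean space.

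In a cone $\R^j\times C(L)$ we write points as $(a,s\ell)$ and call $\R^j\times\{0\}$ the \emph{spine}. Distances $|\ell\ell'|$ in $L$ refer to the length metric. For $s>0$, the vectors opposite to $(a,s\ell)$ are the $(-a,s\ell')$ with $|\ell\ell'|\ge\pi$. The tangent cone at such a point is $\R^{j+1}\times T_\ell L$. Hence every iterated tangent cone of $Y$ has the form $\R^j\times C(L)$, with $j$ maximal and $L$ either empty or an iterated space of directions of $Y$.

For $\xi\in\partial Y$, let $\beta_\xi=-\langle\,\cdot\,,\log_x\xi\rangle$ be the Busemann function of $\log_x\xi$ on $T_x$.

\begin{lemma}\label{lem:log}
As $r\to0$, uniformly for $y,z\in\overline B(x,r)$ and $\xi\in\partial Y$,
\[
d(y,z)=d(\log_xy,\log_xz)+o(r),\qquad 0\le b_\xi(y)-b_\xi(x)-\beta_\xi(\log_xy)\le o(r).
\]
\end{lemma}

\begin{proof}
The first estimate is \cite[Lemma 5.5]{LN19}. The lower bound follows from convexity and the first variation formula. If $p$ lies at distance $Nr$ from $x$ on the ray to $\xi$, then the first estimate gives $b_\xi(y)-b_\xi(x)\le d(y,p)-Nr\le\beta_\xi(\log_xy)+r/N+o(r)$.
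\end{proof}

The same proof gives the first order expansion of distance functions.

\subsection{The structure of $\GCBA$ spaces}

Let $Y^k$ be the set of points with $\dim T_x=k$, let $Y^{>k}=\bigcup_{m>k}Y^m$, and let $\mu_k$ be the restriction of $\cH^k$ to $Y^k$. We use the following results from \cite[Theorems 1.2--1.6 and Sections 10--12]{LN19}. They hold in cocompact Hadamard spaces and in their iterated tangent cones.
\begin{itemize}
\item[(S1)] There is a closed, countably $(k-1)$-rectifiable set $S_k$ of locally finite $\cH^{k-1}$-measure, namely the set of points that are not $(k,\delta)$-strained. Its complement is the disjoint union of two open sets, $M^k\subset Y^k$ and a subset of $Y^{>k}$.
\item[(S2)] The set $M^k$ is dense in $Y^k$. It is covered by open bi-Lipschitz charts to $\R^k$ whose coordinates are distance functions. Moreover, $\mu_k$-almost every point is a Euclidean point of $M^k$, and $\mu_k(B(x,r))\le Cr^k$ locally uniformly.
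\item[(S3)] Outside a countably $(k-2)$-rectifiable set, which is empty for $k=1$, tangent cones have the form $\R^{k-1}\times C(L)$.
\item[(S4)] Under the convergence of the rescaled spaces $(r^{-1}Y,x)$ to $T_x$, the measures $\mu_k$ converge weakly.
\end{itemize}

\subsection{Steady geodesics}

A \emph{pair} $(Y,A)$ consists of such a space $Y$ and a nonempty closed set $A\subset\partial Y$. Its \emph{tangent pair} at $x$ is $(T_x,\log_xA)$. For $x,y\in Y$ and $v\in T_x$ we define
\[
G(x,y)=\max_{\xi\in A}\big(b_\xi(y)-b_\xi(x)\big),\quad
\psi(v)=\max_{\xi\in A}\beta_\xi(v),\quad
\phi(v)=\max_{\xi\in A}\big(-\beta_\xi(v)\big),\quad
\omega=\psi-\phi .
\]
The functions $\psi$ and $\phi$ are $1$-Lipschitz on $T_x$, and $\omega$ is odd at Euclidean points. By Lemma \ref{lem:log}, $G$ converges under rescaling to the function $G$ of the tangent pair.

For a geodesic $\gamma$ and $s<t$, the convexity of $b_\xi\circ\gamma$ gives
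\begin{equation}\label{eq:mono}
\psi(\gamma^+(s))\le\frac{G(\gamma(s),\gamma(t))}{t-s}\le\phi(\gamma^-(t))\le\psi(\gamma^+(t)).
\end{equation}
The first term is the limit of the second as $t\downarrow s$. Thus $\psi(\gamma^+(t))$ is nondecreasing and right-continuous, with left limit $\phi(\gamma^-(t))$. Applying this also to the reversed geodesic, we see that $\omega(\gamma^+(t))$ is nondecreasing and right-continuous. Its \emph{jump} at $t$ is
\[
\omega(\gamma^+(t))+\omega(\gamma^-(t))\ge0 .
\]

\begin{definition}
A geodesic $\gamma$ is \emph{steady} if $\omega\circ\gamma^+$ is constant. The pair is \emph{full at $x$} if every direction at $x$ equals $c^+(0)$ for some steady line $c$. It is \emph{full} if this holds at every point.
\end{definition}

By \eqref{eq:mono}, $\gamma$ is steady if and only if $G(\gamma(s),\gamma(t))/(t-s)$ and $G(\gamma(t),\gamma(s))/(t-s)$ do not depend on $s<t$. Hence steadiness passes to limits, including limits in tangent pairs. Two steady geodesics issuing in antipodal directions $u,v$ with $\omega(u)+\omega(v)=0$ form a steady geodesic.

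\begin{lemma}\label{lem:limit}
\begin{itemize}
\item[(i)] Let $y_i\to x$ be such that the directions of $[x,y_i]$ converge to $v\in\Sigma_x$. Let $c_i$ be steady geodesics, on a fixed interval around $0$, with $c_i(0)=y_i\in[x,c_i(t)]$ for $t\ge0$. Then a subsequence converges to a steady geodesic $c$ with $c^+(0)=v$.
\item[(ii)] Suppose that $(Y,A)$ is full on $M^m$ for all $m>k$. Then it is full on the interior of $Y^{>k}$, and every tangent pair $(T,\log_zA)$ is full on the interior of $T^{>k}$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (i) follows from the continuity of $\log_x$. The first claim of (ii) follows from (i) and (S2). By (S4), every $y\in T^{>k}$ is a limit of points of some $M^m$ with $m>k$. So every segment ending at $y$ is continued by the forward half of a steady line through $y$. Now apply (i) in $T$.
\end{proof}

\subsection{The flux}

At a Euclidean point $x\in Y^k$ let $V(x)=\int_{|v|\le1}\omega(v)\,v\,dv\in T_x$. This is a bounded Borel vector field. For a compactly supported Lipschitz function $\chi$ we set
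\[
\cD_k(\chi)=-\int\langle V,\nabla\chi\rangle\,d\mu_k .
\]
A \emph{cutoff} is a smooth compactly supported function $\eta\colon[0,\infty)\to[0,1]$ that equals $1$ near $0$. The pair is \emph{balanced} if $\cD_k(\eta\circ d_y)=0$ for all $k$, all $y\in Y$ and all cutoffs $\eta$. Here $d_y=d(y,\cdot)$.

\begin{lemma}\label{lem:flux}
Let $r_i\to0$, and let $y_i\in r_i^{-1}Y$ converge to $y\in T_z$. Then $r_i^{1-k}\cD_k(\eta(d_{y_i}/r_i))$ converges to the flux $\cD_k(\eta\circ d_y)$ of the tangent pair. In particular, tangent pairs of balanced pairs are balanced.
\end{lemma}

\begin{proof}
Let $x_i\in r_i^{-1}Y$ and $x\in T_z$ be Euclidean points of dimension $k$ with $x_i\to x$. Angles are upper semicontinuous. Applying this also to supplementary angles, we see that the angles at $x_i$ between converging rays converge. So we can identify $T_{x_i}$ with $T_x$ in such a way that the sets $\log_{x_i}A$, and the gradients of $\eta(d_{y_i}/r_i)$ in the rescaled metric, converge. Thus the integrands are bounded and converge along every such sequence. The claim follows from (S2) and (S4).
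\end{proof}

Suppose now that $T_z=\R^{k-1}\times C(L)$. For $a\in\R^{k-1}$ and $s>0$ we put
\[
J(\ell,\ell')=J_{a,s}(\ell,\ell')=\omega(a,s\ell)+\omega(-a,s\ell').
\]
If $|\ell\ell'|\ge\pi$, this is a multiple of the jump of a line through $z$, so it is nonnegative. Geodesics in spine directions have no jump at $z$, because each $\beta_\xi$ is linear on the spine.

\begin{lemma}\label{lem:wall}
In this setting, assume that $(Y,A)$ is full on $M^m$ for all $m>k$, and let $\eta$ be a cutoff. Then $\cD_k(\eta\circ d_0)\ge0$ in the tangent pair. If equality holds, then $J(\ell,\ell')=0$ whenever $\ell$ and $\ell'$ lie in different components of $L$, and every $u\in\Sigma_z$ has an antipode $v$ with $\omega(u)+\omega(v)=0$.
\end{lemma}

\begin{proof}
Let $\ell$ be a non-isolated point of $L$. We claim that there are $\ell',\ell''$ at distance $\pi$ from $\ell$ with
\begin{equation}\label{eq:partner}
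J(\ell,\ell')=J(\ell'',\ell)=0 .
\end{equation}
By Lemma \ref{lem:limit}, $T_z$ is full at the point $(0,\ell)$. Take a steady line through it with velocity proportional to $(a,se)$, where $e$ makes a small angle $\alpha>0$ with the outward radial direction of $C(L)$. It misses the spine and projects to a geodesic of length $\pi$ in $L$, from some $\ell'$ to a point $\ell_\alpha$ with $|\ell\ell_\alpha|=\alpha$. Its rescalings converge to a steady line through the origin, so $J(\ell_\alpha,\ell')=0$. We obtain $\ell'$ by letting $\alpha\to0$, and $\ell''$ by replacing $a$ with $-a$.

Up to a null set, the $k$-dimensional part of $T_z$ is the union of the half-spaces over the finitely many isolated points $q\in L$. Each $\beta_\xi$ is linear on these, so $V$ is constant on each of them. Integration by parts gives
\[
\cD_k(\eta\circ d_0)=\Big(\int_{\R^{k-1}}\eta(|a|)\,da\Big)\int_{|a|^2+s^2\le1,\ s>0}s\sum_qJ_{a,s}(q,q)\,da\,ds .
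\]
If $L$ is finite and nonempty, it has at least two points. For $q\ne q'$ we have $J(q,q)+J(q',q')=J(q,q')+J(q',q)\ge0$. Hence the sum over $q$ is nonnegative, and if it vanishes then so do all $J(q,q')$ with $q\neq q'$.

If $L$ has a non-isolated point $\ell$, then $J(q,q)=J(q,\ell')+J(\ell,q)\ge0$ by \eqref{eq:partner}. In the equality case $J(q,q)=0$, and we put $q'=q''=q$. For $\ell$ and $n$ in different components we then get
\[
J(\ell,n)+J(n'',\ell')=J(\ell,\ell')+J(n'',n)=0,
\]
so $J(\ell,n)=0$. The last assertion follows from this for isolated points of $L$, and from \eqref{eq:partner} for the others.
\end{proof}

\section{Proof of the main theorem}

Theorem \ref{thm:main} rests on three results, which are proved in the subsequent subsections. Only the first involves the group.

\begin{proposition}\label{prop:full}
Let $\Gamma$ act geometrically on a Hadamard space $X$, and let $A\subset\partial X$ be nonempty, closed and invariant. Then $(X,A)$ is full and balanced.
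\end{proposition}

\begin{proposition}\label{prop:jump}
In a full pair, every line without jumps is steady.
\end{proposition}

\begin{proposition}\label{prop:link}
Let $L$ be a compact, geodesically complete $\CAT(1)$ length space. Let $f\colon L\to\R$ be continuous, with $f(x)+f(y)=0$ whenever $|xy|=\pi$ and $f(x)+f(y)\ge0$ whenever $|xy|>\pi$. If the inequality is strict for some $x,y$, then $L$ is of the form {\rm(E1)} or {\rm(E2)}.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $A$ be nonempty, closed and invariant. By Proposition \ref{prop:full} and Lemmas \ref{lem:limit} and \ref{lem:flux}, the pair $(X,A)$ and all its iterated tangent pairs are full and balanced. We claim that in none of them does a line have a jump.

Consider a point $z$ of one of these spaces, and write $T_z=\R^j\times C(L)$ with $j$ maximal. We argue by descending induction on $j\le\dim X$. There is no jump at $z$ if $L$ is empty. Otherwise, the induction hypothesis applies to the points of $T_z$ off the spine. By Proposition \ref{prop:jump}, all lines of $T_z$ that miss the spine are steady.

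If $|\ell\ell'|=\pi$, a geodesic from $\ell$ to $\ell'$ spans a flat half-plane in $C(L)$. So the line through the origin with directions $(a,s\ell)$ and $(-a,s\ell')$ is a limit of lines missing the spine, and $J(\ell,\ell')=0$. The function $f(\ell)=J(\ell,\ell)$ satisfies
\[
f(\ell)+f(\ell')=J(\ell,\ell')+J(\ell',\ell).
\]
No component of $L$ is exceptional. Hence Proposition \ref{prop:link} gives $J(\ell,\ell')=0$ whenever $\pi\le|\ell\ell'|<\infty$. Lemma \ref{lem:wall} gives the same for points in different components. This proves the claim. By Proposition \ref{prop:jump}, all lines of $X$ are steady.

For a ray $c$ with endpoint $\zeta$, we thus have $G(c(t),c(0))=\alpha(\zeta)t$. The slope $\alpha(\zeta)$ does not depend on $c(0)$, because $G$ is Lipschitz. So $\alpha$ is a continuous invariant function on $\partial X$, and it equals $1$ on $A$. Conversely, if $\alpha(\zeta)=1$, then for every $t$ some ray from $c(0)$ to a point of $A$ passes through $c(t)$. Hence $\zeta\in A$.

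Let now a line through $o$ join $\eta$ to $\zeta$, and let $A$ be the set of points dual to $\eta$. It is closed and invariant, and it is nonempty by cocompactness. Choose $g_i$ with $g_i^{-1}o\to\eta$ and $g_io\to\xi\in A$. For every $y\in X$,
\[
\angle_y(g_io,g_i\zeta)=\angle_{g_i^{-1}y}(o,\zeta)\le\pi-\angle_o(g_i^{-1}y,\zeta)\to0 .
\]
Hence $g_i\zeta\to\xi$, so $\alpha(\zeta)=1$ and $\zeta\in A$. This is the duality condition.
\end{proof}

\subsection{Finding steady lines}

\begin{proof}[Proof of Proposition \ref{prop:full}]
We show by descending induction on $k$ that $\cD_k=0$ and that $(X,A)$ is full on $M=M^k$. This suffices, by Lemma \ref{lem:limit}(ii). Assume that the pair is full on $M^m$ for all $m>k$.

\emph{Step 1: a local geodesic flow.} Let $x\in M$ be Euclidean and put $r(x)=\frac1{10}\min\{1,d(x,X\setminus M)\}$. We claim that almost every $v\in T_x$ with $|v|<r(x)$ has exactly one preimage under $\log_x$. Almost every fibre is finite by the area formula, so it suffices to show that fibres are connected.

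The ball $B=B(x,5r(x))$ is a contractible $k$-manifold. Let $x'\in B$ lie in the direction $-v$, and put
\[
C=\{z\in B:x\in[x',z]\}=B\cap\log_x^{-1}([0,\infty)v).
\]
This set is connected and closed in $B$, and $B\setminus C$ is star-shaped with respect to $x'$. Poincar\'e duality gives $\check H^1_c(C)\cong H_{k-1}(B,B\setminus C)=0$, so $C$ has only one end. The set $C\setminus\overline B(x,|v|)$ projects radially onto $\log_x^{-1}(v)$. If this fibre were disconnected, $C$ would have two ends by geodesic completeness. The claim follows.

Let $\mathbf m$ be the measure $dv\,d\mu_k(x)$ on tangent vectors. Let $\Lambda$ be its pull-back under $(x,y)\mapsto\log_xy$ to the set of pairs with $d(x,y)<\min\{r(x),r(y)\}$. We show that $\Lambda$ is symmetric.

In charts as in (S2), with coordinates $a$ for $x$ and $b$ for $y$, put $E(a,b)=\frac12d(x,y)^2$. At a Euclidean point $x$ the chart has an invertible linear differential $P_x$, and $d\mu_k=|\det P_x|^{-1}da$ by \cite{Kir}. The first variation formula reads $\partial_aE=-(P_x^{-1})^*\log_xy$. This is Lipschitz in $b$, uniformly in $a$. By the area formula,
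\[
\Lambda=|\det\partial_b\partial_aE|\,da\,db .
\]
The pointwise derivative $\partial_b\partial_aE$ agrees almost everywhere with the distributional one, and so does $\partial_a\partial_bE$. Hence $\Lambda$ is symmetric.

Consequently, the rule $\Phi_t(t^{-1}\log_xy)=-t^{-1}\log_yx$ defines almost everywhere a local flow on the tangent vectors of $M$. It preserves $\mathbf m$ and the norm, and $\omega\circ\Phi_t\ge\omega$ for $t>0$.

Write $\mathbf p(v)$ for the base point of $v$. For a Lipschitz function $\chi\ge0$ with compact support disjoint from $S_k$, and small $t>0$, we get
\begin{equation}\label{eq:diss}
0\le\frac1t\int_{|v|\le1}(\chi\circ\mathbf p)\,(\omega\circ\Phi_t-\omega)\,d\mathbf m
=\int_{|v|\le1}\frac{\chi\circ\mathbf p\circ\Phi_{-t}-\chi\circ\mathbf p}{t}\,\omega\,d\mathbf m
\xrightarrow[t\to0]{}\cD_k(\chi).
\end{equation}

\emph{Step 2: $\cD_k(\chi)\ge0$ for every $\chi\ge0$.} Let $S=S_k\cap\operatorname{supp}\chi$. Fix a small $\tau>0$ and a cutoff $\eta$ that equals $1$ on $[0,1-\tau/2]$, vanishes on $[1,\infty)$ and is $4/\tau$-Lipschitz. Constants $C$ below do not depend on $\tau$.

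At $\cH^{k-1}$-almost every $z\in S$, the set $S$ has density one \cite{Kir}, and $T_z$ splits as in (S3). For such $z$, Lemmas \ref{lem:flux} and \ref{lem:wall} give $\cD_k(\eta(d_z/r))\ge-\tau r^{k-1}$ for all small $r$. Vitali's theorem \cite[Section 3.4]{HKST} provides finitely many disjoint balls $B(z_i,r_i)$ with this property, such that $r_i<\tau^2$, $\sum r_i^{k-1}\le C$, and
\[
S'=S\setminus\bigcup_iB(z_i,(1-\tau)r_i)\quad\text{satisfies}\quad\cH^{k-1}(S')\le C\tau .
\]
Put $\eta_1=\sum_i\eta(d_{z_i}/r_i)$. Freezing $\chi$ at the centres and using (S2), we get
\[
\cD_k(\chi\eta_1)\ge-C\sum_i\big(\tau r_i^{k-1}+r_i^k/\tau\big)\ge-C\tau .
\]

Next, cover the compact set $S'$ by finitely many balls with arbitrarily small radii $\rho_i$ and $\sum\rho_i^{k-1}\le C\tau$. This gives a Lipschitz function $0\le\eta_2\le1$ that equals $1$ near $S'$, has $\int|\nabla\eta_2|\,d\mu_k\le C\tau$, and has support of arbitrarily small measure. Hence $|\cD_k(\chi(1-\eta_1)\eta_2)|\le C\tau$. The remaining term $\chi(1-\eta_1)(1-\eta_2)$ is covered by \eqref{eq:diss}. So $\cD_k(\chi)\ge-C\tau$, and we let $\tau\to0$.

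\emph{Step 3: $\cD_k=0$.} Choose a compactly supported Lipschitz function $\chi_0\ge0$ with $\sum_{g\in\Gamma}\chi_0\circ g=1$. Since $V$ is invariant,
\[
\cD_k(\chi_0)=-\sum_g\int(\chi_0\circ g)\langle V,\nabla\chi_0\rangle\,d\mu_k
=-\int\chi_0\Big\langle V,\nabla\sum_g\chi_0\circ g^{-1}\Big\rangle d\mu_k=0 .
\]
Every $|\chi|$ is dominated by a finite sum of translates of $\chi_0$. So $\cD_k=0$ by Step 2. By Lemma \ref{lem:flux}, the equality case of Lemma \ref{lem:wall} now holds at every point where $T_z$ splits off $\R^{k-1}$.

\emph{Step 4: short steady geodesics.} Let $B$ be a small ball in $M$, and let $t>0$ be small. Choose $\chi$ as in \eqref{eq:diss} with $\chi=1$ on the $t$-neighbourhood of $B$. Dividing $[0,t]$ into $N$ equal parts and using the invariance of $\mathbf m$, we get
\[
\int_{|v|\le1,\ \mathbf p(v)\in B}(\omega\circ\Phi_t-\omega)\,d\mathbf m
\le N\int_{|v|\le1}(\chi\circ\mathbf p)(\omega\circ\Phi_{t/N}-\omega)\,d\mathbf m
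\xrightarrow[N\to\infty]{}t\,\cD_k(\chi)=0 .
\]
So almost all orbits of the local flow are steady. By compactness and Lemma \ref{lem:limit}(i), every direction at every point of $M$ equals $c^+(0)$ for a steady geodesic $c\colon[-\rho,\rho]\to X$, with $\rho>0$ locally uniform. By Lemma \ref{lem:limit}(ii) and (S1), the same holds on all of $X\setminus S_k$.

If a steady geodesic ends at a point of $X\setminus S_k$ with backward direction $u$, choose such a $c$ with $c^+(0)=u$ and append its backward half. The result is steady. Thus steady geodesics can be extended steadily until they meet $S_k$.

\emph{Step 5: steady lines.} Let $x\in M$ be Euclidean. For $v\in\Sigma_x=S^{k-1}$, let $C_v$ be the union of all rays with initial direction $v$. The radial projection $X\setminus\{x\}\to S^{k-1}$ is locally Lipschitz. By (S1), (S3) and the area formula, the following holds for almost every $v$: the set $C_v\cap S_k$ is finite in every ball, and all tangent cones at points of $C_v$ split off $\R^{k-1}$.

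Fix such a $v$. Let $0=t_0<t_1<\dots$ tend to infinity and include the distances from $x$ to the points of $C_v\cap S_k$. Suppose that we have a steady geodesic of length $t_i$ with direction $v$, ending at $z$. By Step 3 there is an antipode $w$ of its backward direction that creates no jump. For $i=0$ we take $w=v$.

Let $\gamma$ start at $z$ in the direction $w$. By Step 4, for small $\eps>0$ there is a steady geodesic tangent to $\gamma$ at $\gamma(\eps)$ that continues up to distance $t_{i+1}$ from $x$. Indeed, it stays in $C_v$ and therefore avoids $S_k$ until then. As $\eps\to0$, we obtain a steady geodesic from $z$ with direction $w$. It prolongs the given one to length $t_{i+1}$.

So almost every direction at $x$ is tangent to a steady ray, and by compactness every direction is. Two steady rays in opposite directions form a steady line, since $\omega$ is odd at $x$. By Lemma \ref{lem:limit}(i), the pair is full on $M$.
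\end{proof}

\subsection{Summing the errors along a geodesic}

Fix a closed ball $B\subset Y$ and $\eps>0$. There is a finite set $Z_\eps\subset\partial Y$ with the following property. For all $p,z\in B$ there is $\zeta\in Z_\eps$ such that the point $z'$ at distance $d(p,z)$ from $p$ on the ray to $\zeta$ satisfies $d(z,z')\le\eps\,d(p,z)$. Indeed, we may extend $[p,z]$ to a ray, and then use the compactness of $B\times\partial Y$ and the convexity of the distance between rays. In particular, $Z=Z_{1/2}$ satisfies
\begin{equation}\label{eq:net}
d(p,z)\le2\max_{\zeta\in Z}\big(b_\zeta(p)-b_\zeta(z)\big)\qquad(p,z\in B).
\end{equation}

\begin{lemma}\label{lem:excess}
There is $N=N(B,\eps)$ such that every geodesic $\sigma\colon[0,N\rho]\to B$ contains a point $p$ with
\[
d(\sigma(0),z)+d(z,\sigma(N\rho))\le N\rho+\eps\rho\qquad\text{for all }z\in B\cap\overline B(p,\rho).
\]
\end{lemma}

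\begin{proof}
Let $a=4\rho/\eps$, let $n\ge8|Z_{\eps/4}|/\eps$ be an integer, and put $N=8n/\eps$. Divide $\sigma$ into $n$ pieces of length $2a$. The slope of each $b_\zeta\circ\sigma$ increases by at most $2$ in total. So one piece, with midpoint $p$ and endpoints $y^\pm$, satisfies
\[
b_\zeta(y^+)+b_\zeta(y^-)-2b_\zeta(p)\le a\eps/4\qquad\text{for all }\zeta\in Z_{\eps/4}.
\]
Given $z$, choose $\zeta$ and $z'$ as above, and let $t=d(p,z)\le\rho$. Along the ray $c$ from $p$ to $\zeta$, the function $d(y^\pm,c(t))^2-t^2$ is convex, with asymptotic slope $2(b_\zeta(y^\pm)-b_\zeta(p))$. Therefore
\[
d(y^\pm,z')\le a+\frac{t^2}{2a}+\frac ta\big(b_\zeta(y^\pm)-b_\zeta(p)\big).
\]
Adding the two inequalities gives $d(y^-,z')+d(z',y^+)\le2a+\eps\rho/2$. Since $d(z,z')\le\eps\rho/4$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:jump}]
Let $\gamma$ be a line without jumps, so that $h(t)=\psi(\gamma^+(t))$ is continuous. It suffices to show that $h$ is constant on every compact interval, since the same then applies to the reversed line.

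Let $B$ contain the $10$-neighbourhood of the corresponding segment, and put
\[
\kappa(t)=t+\sum_{\zeta\in Z}(b_\zeta\circ\gamma)'(t+).
\]
This function is increasing and right-continuous. It controls the branching along $\gamma$: if $c$ is any line with $c^+(0)=\gamma^+(t)$, then
\begin{equation}\label{eq:branch}
d(c(s),\gamma(t+s))\le2|s|\,|\kappa(t+s)-\kappa(t)|\qquad(|s|\le1).
\end{equation}
Indeed, $b_\zeta\circ c$ lies above the right tangent line of $b_\zeta\circ\gamma$ at $t$, and we can apply \eqref{eq:net}.

Fix a continuity point $t$ of $\kappa$. Write $x=\gamma(t)$, $v=\gamma^+(t)$ and $\Delta(r)=\kappa(t+r)-\kappa(t)$. By \eqref{eq:branch}, $\gamma^-(t)$ is the only antipode of $v$. Hence $T_x$ is a union of flat half-planes bounded by the line through $v$. Each $\beta_\zeta$ is convex, homogeneous and linear on that line, so it is linear on each of these half-planes.

\emph{Step 1.} We claim that for every $\eps>0$ and all small $r$, the point $y=\gamma(t+r)$ satisfies
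\begin{equation}\label{eq:upper}
G(x,y)\le r\,h(t)+4\eps r\,\Delta(r).
\end{equation}
Choose $\xi\in A$ with $G(x,y)=b_\xi(y)-b_\xi(x)$. By geodesic completeness there is a geodesic $\sigma\colon[0,r]\to Y$ from $y$ with $b_\xi(\sigma(s))=b_\xi(y)+s$. Let $w_s$, $s\in[0,r]$, be the affinely parametrized segment in $T_x$ from $rv$ to $\log_x\sigma(r)$. By fullness there are points $z_s$ with $\log_xz_s=w_s$ such that $[x,z_s]$ is steady.

For $\zeta\in Z$, the function $b_\zeta(\sigma(s))-b_\zeta(x)-\beta_\zeta(w_s)$ is convex in $s$, because its last term is affine. At $s=0$ it is at most $r\Delta(r)$. At $s=r$ it is at most $\delta r$, where $\delta=\delta(r)\to0$ by Lemma \ref{lem:log}. Since $b_\zeta(z_s)-b_\zeta(x)\ge\beta_\zeta(w_s)$, we deduce from \eqref{eq:net} that
\[
d(\sigma(s),z_s)\le2\big(r\Delta(r)+\delta s\big).
\]
Let $N$ be given by Lemma \ref{lem:excess} and put $\rho=4r\Delta(r)$. For small $r$ we have $N\rho\le r$ and $4N\delta\le1$. So $d(\sigma(s),z_s)\le\rho$ for all $s\le N\rho$.

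Let $\sigma(s)$ be the point provided by the lemma, and write $z=z_s$ and $y'=\sigma(N\rho)$. As $[x,z]$ is steady, we have $G(x,z)=\psi(\log_xz)\le rh(t)+d(y,z)$. Therefore
\begin{align*}
G(x,y)+N\rho=b_\xi(y')-b_\xi(x)&\le G(x,z)+d(z,y')\\
&\le rh(t)+d(y,z)+d(z,y')\le rh(t)+N\rho+\eps\rho .
\end{align*}
This is \eqref{eq:upper}.

\emph{Step 2.} Let $0<\lambda<1$ and $t'=t+\lambda r$. Let $c$ be a steady line with $c^+(0)=\gamma^+(t')$. Choose $\xi\in A$ with $b_\xi(c(1))-b_\xi(c(-1))=2h(t')$. All slopes of $b_\xi\circ c$ are at most $h(t')$, so $b_\xi\circ c$ is affine on $[-1,1]$.

Convexity on $[t',t+r]$ gives $b_\xi(y)\ge b_\xi(c(0))+(1-\lambda)r\,h(t')$. By \eqref{eq:branch}, we also have $b_\xi(x)\le b_\xi(c(0))-\lambda r\,h(t')+2\lambda r\Delta(\lambda r)$. Subtracting, and comparing with \eqref{eq:upper} for $\eps=\lambda^2$, we find that for small $r$
\[
h(t+\lambda r)-h(t)\le4\lambda^2\Delta(r)+2\lambda\Delta(\lambda r).
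\]
There are arbitrarily small $r$ with $\Delta(r)\le(2/\lambda)\Delta(\lambda r)$. Otherwise $\Delta(\lambda^ir)\le(\lambda/2)^i\Delta(r)$ for some $r$ and all $i$, which contradicts $\Delta(s)\ge s$. For these $r$, the right-hand side above is at most $10\lambda\Delta(\lambda r)$. As $\lambda$ is arbitrary,
\begin{equation}\label{eq:dini}
\liminf_{r\downarrow0}\frac{h(t+r)-h(t)}{\kappa(t+r)-\kappa(t)}=0
\end{equation}
at every continuity point $t$ of $\kappa$.

\emph{Step 3.} Suppose that $h(t_0)<h(t_1)$. For small $\eps>0$, the function $g=h-\eps\kappa$ satisfies $g(t_0)<g(t_1)$. It is right-continuous and lower semicontinuous. Choose a value $e\in(g(t_0),g(t_1))$ that $g$ does not take at any of the countably many discontinuities of $\kappa$. Let $t$ be the last point of $[t_0,t_1]$ with $g(t)\le e$. Then $g(t)=e$ and $g>e$ on $(t,t_1]$, which contradicts \eqref{eq:dini}.
\end{proof}

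\subsection{Classifying the links that allow a jump}

We use two facts about $\CAT(1)$ spaces. The first is the \emph{lune lemma}: the union of all geodesics between two points at distance $\pi$ is a spherical suspension \cite[Lemma 2.5]{BB99}, \cite[Lemma 4.1]{Ly}. In particular, two such geodesics make the same angle at both ends, and they coincide if this angle is zero. The second is that, in a geodesically complete space, a closed convex subset containing all antipodes of its points is a factor of a spherical join decomposition \cite[Section 4]{Ly}.

\begin{proof}[Proof of Proposition \ref{prop:link}]
Let $S(x)=\{y:|xy|=\pi\}$. By shortening or extending a geodesic we see that
\begin{equation}\label{eq:lift}
\text{for all $x,y\in L$ there is $y'\in S(y)$ with }|xy'|=\big|\pi-|xy|\big| .
\end{equation}
Call two sets $C,C'$ \emph{opposite} if $x\in C\Leftrightarrow y\in C'$ whenever $|xy|=\pi$. In that case \eqref{eq:lift} gives $d(x,C)=d(y,C')$ whenever $|xy|=\pi$. So $d(\cdot,C)$ belongs to the set $\cA$ of continuous functions that are constant on every $S(x)$.

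\emph{Step 1: two opposite sets.} The sets $K_0$ and $K_0'$ where $f$ is minimal and maximal are opposite, and $K_0\neq L$. Every point at distance at least $\pi$ from a point of $K_0$ lies in $K_0'$.

Let $\rho$ be the maximum of $d(\cdot,L\setminus K_0)$, and let $K\subset K_0$ be the set where it is attained. Define $K'\subset K_0'$ in the same way. These sets are opposite and have empty interior. If $k\in K$ and $|kz|\ge\pi$, then $z\in K_0'$, and $B(z,\rho)\subset K_0'$ by \eqref{eq:lift}; thus $z\in K'$. Since $K'$ has empty interior, $L=\overline B(k,\pi)$ for every $k\in K$.

Put $\theta=d(\cdot,K)$ and $\theta'=d(\cdot,K')$. Extending a geodesic from $k$ through $x$ to a point of $S(k)\subset K'$, we get
\begin{equation}\label{eq:far}
|kx|\le\pi-\theta'(x)\quad(k\in K),\qquad\text{hence}\qquad|xy|\le\pi-\theta'(x)+\theta(y).
\end{equation}
Let $U(x)=\{y:|xy|>\pi\}$. If $U(l)$ were empty for all $l\in K'$, we would also have $|xy|\le\pi+\theta'(x)-\theta(y)$. Then $L$ would have diameter $\pi$, contrary to the hypothesis. So we may fix $l\in K'$ with $U(l)\neq\emptyset$. Let $l'$ be a farthest point from $l$, and write $|ll'|=\pi+D$.

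\emph{Step 2: $\theta+\theta'=D$, and every function in $\cA$ is a function of $\theta$.} Identify the points of $L$ that $\cA$ does not separate, and let $\delta\colon L\to W$ be the quotient map. Each class is opposite to a class. So the distance functions to classes lie in $\cA$. Hence $W$ is a connected metric space, $\delta$ is open, and opposition is an isometric involution $*$ of $W$.

Let $\hat U=U(l)\cup S(l)$. On $\hat U$ we have $\theta=|l\,\cdot\,|-\pi$, by \eqref{eq:far} and because $S(l)\subset K$. Let $y,y'\in\hat U$ have the same value $\theta=t$. Let $x$ be the point at distance $t$ from $l$ on a geodesic to $y$. Then $|xy|=\pi$, so $\theta'(x)=t$. The triangle inequality and \eqref{eq:far} give $|xy'|=\pi$. Hence $\delta(y)=\delta(y')$. So $\theta$ maps $\delta(\hat U)$ isometrically onto $[0,D]$.

If $|xl|<D$, then $\pi<|xl'|\le\pi+D$. By \eqref{eq:lift}, $S(x)$ meets $\overline B(l',D)\subset\hat U$. Therefore the closed set $\delta(\hat U)=\delta(U(l))\cup\{\delta(l)^*\}$ is also a neighbourhood of $\delta(l)^*$. It is thus open, and equal to $W$. Since $f\neq0$, the involution is nontrivial. So it is the flip of $[0,D]$, and $\theta'=D-\theta$.

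\emph{Step 3: zigzags.} We call the points of $K\cup K'$ \emph{vertices} and all other points \emph{regular}. A \emph{flag} is a geodesic of length $D$ between $K$ and $K'$. Every point lies on a flag, so regular points are dense. At a regular point, any direction along which $\theta$ increases at unit speed is antipodal to any direction along which it decreases at unit speed.

The \emph{profile} $p=\theta\circ\sigma$ of a local geodesic $\sigma\colon\R\to L$ satisfies $p(t+\pi)=D-p(t)$. It depends only on $\sigma^+(0)$, because the past of one such geodesic can be joined to the future of another. For regular $x$, let $p_x$ be the profile of a local geodesic that follows a flag from $K$ to $K'$ and passes through $x$ at time $0$. It does not depend on the flag, since halves of flags through $x$ can be recombined. It is continuous in $x$ by compactness.

Let $y\in S(x)$. By \eqref{eq:far}, the initial vertex of the flag lies on a geodesic from $x$ to $y$. So we may assume that $\sigma(-\pi)=y$. Then $t\mapsto\sigma(-\pi-t)$ follows a flag through $y$, and $p_y(t)=D-p_x(-t)$. Thus, for each $t$, the function $x\mapsto\theta(x)\theta'(x)p_x(t)$, extended by zero, lies in $\cA$. By Step 2, all local geodesics that follow a flag from $K$ on $[0,D]$ have the same profile $g$. Moreover, $g(D-t)=D-g(t)$.

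Let $x$ be a vertex and $y\in S(x)$. The interior of a flag issuing from $x$ misses $S(y)$. So either it lies in $U(y)$, and the flag prolongs every geodesic from $y$ to $x$, or it lies in $B(y,\pi)$. In the latter case the flag lies on a geodesic from $x$ to $y$, by the argument for \eqref{eq:far}. Flags of these two kinds are antipodal at $x$.

At a point $k\in\partial U(l)$ both kinds occur, as limits of flags through nearby regular points. Hence $g$ is even. It follows that $g(t)=d(t,2D\Z)$. Since $g(\pi)=D$, we get $\pi=mD$ with $m$ odd. We call a local geodesic a \emph{zigzag} if its profile is a translate of $g$. This is the case as soon as it is tangent to a flag.

If $m=1$, then $K$ is a single point $k$ by \eqref{eq:far}. For $l\in K'$, the ball $\overline B(l,\pi)$ is the union of the geodesics from $l$ to $k$, so it is a suspension. Distinct points of $K'$ are at distance $2\pi$, and there are at least two of them. So $L$ is of the form (E1). From now on let $m\ge3$.

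\emph{Step 4: if $k\in\partial U(l)$ for some $l\in K'$, then every direction at $k$ is tangent to a flag.} Let $\Sigma=S^0*\Sigma_kL$, with poles $k$ and $\bar k$, and with distances truncated at $\pi$. Let $\log\colon L\to\Sigma$ be the spherical logarithm at $k$, which is $1$-Lipschitz and onto. Profiles depend only on directions, so $\theta=\Theta\circ\log$ for a function $\Theta$ on $\Sigma$. Antipodes $a,b\in\Sigma$ lift to points at distance $\pi$, so $\Theta(a)+\Theta(b)=D$.

We claim that $\Theta=d(\cdot,\log K)$. The inequality $\ge$ is clear. Given $a\in\Sigma$ and $w=\log k'$ with $k'\in K$, take an antipode $b=\log y$ of $a$ with $|bw|=\pi-|aw|$. By \eqref{eq:far},
\[
\pi-|aw|\le|yk'|\le\pi-\theta'(y)=\pi-\Theta(a),
\]
which proves the claim. Passing to antipodes, we get $D-\Theta=d(\cdot,\log K')$ and $\pi-\Theta(a)=\max_{u\in\log K'}|au|$.

So vertices, flags and profiles make sense in $\Sigma$, and flags again extend to zigzags. To see the latter, lift a regular point $a$ and one of its antipodes to points at distance $\pi$. A flag through the first lift extends to a zigzag of length $\pi$ ending at the second. Its image is a geodesic of $\Sigma$ with the same profile.

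The function $|a|\cos\Theta$ on $C(\Sigma)$ is a maximum of Busemann functions, hence convex. The same holds with $D-\Theta$ in place of $\Theta$. This has the following consequence.
\begin{itemize}
\item[(C)] Let $a_1,a_2$ lie on flags issuing from a vertex $w\in\Sigma$, and let $w,a_1,a_2$ span a convex spherical triangle. Then every $a\in[a_1,a_2]$ lies on a flag issuing from $w$.
\end{itemize}
Indeed, suppose for instance that $\Theta(w)=0$. On the cone over the triangle, $\langle\cdot,w\rangle$ is linear and agrees with $|a|\cos\Theta$ at $a_1$ and $a_2$. Hence $\Theta(a)\ge|aw|$.

Let $H\subset\Sigma_kL$ be the set of directions of flags. It is closed, it is convex by (C), and it contains all antipodes of its points since $g$ is even. So $\Sigma_kL=H^\perp*H$, and $\Sigma=Q*H$ with $Q=S^0*H^\perp$. We must show that $H^\perp$ is empty.

By Step 3, $H=H_1\sqcup H_2$, where the flags in $H_1$ lead to $l$ and those in $H_2$ enter $U(l)$. Both sets are nonempty, and they are mutually antipodal. Two antipodal flags at $l$ extend to geodesics to $k$, because $U(k)=\emptyset$. By the lune lemma, $H_1$ therefore contains a pair of antipodes.

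Write points of $\Sigma$ as $(q,sh)$ with $q\in C(Q)$ and $h\in H$. If $\bar q$ is opposite to $q$ and $h,h'$ are antipodes, then $\Theta(q,sh)=D-\Theta(\bar q,sh')$. Using the three kinds of antipodal pairs just found, we conclude that $\Theta(q,sh)$ does not depend on $h$.

Let $a=(q,sh)$ be regular, with $0<s<1$. By this independence, $a$ has a nearest point of $\log K$ in the convex set $Q*h$. Extend the segment to that point inside $Q*h$. We obtain a zigzag along which $s''+s=0$. So it reaches $Q$ transversally, at a point $q_1$.

Let $(b,\lambda h)$, with $b\in T_{q_1}Q$ and $\lambda>0$, be its backward direction at $q_1$. It continues in a direction $(\bar b,\lambda h')$. By independence, the direction $(\bar b,\lambda h)$ has the same profile as this continuation. The directions $(b,\lambda h)$ and $(\bar b,\lambda h)$ are not antipodal. Hence $q_1$ cannot be regular, and both are tangent to flags. By (C), the segment $[q_1,h]$ is a zigzag.

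The point $h$ is regular, since $\Theta(h)=g(\pi/2)=D/2$. The meridian from $k$ to $\bar k$ through $h$ is a zigzag too. So the direction from $h$ to $q_1$ is antipodal to the direction to one of the poles. Thus $q_1$ is antipodal to a pole in $Q$, which means that $q_1$ is a pole. Hence $a$ lies on a meridian that is a zigzag, that is, $a\in S^0*H$. Such points $a$ are dense in $\Sigma$, so $H^\perp=\emptyset$.

\emph{Step 5: $L$ is a graph.} Let $I=\bigcup_{l\in K'}\partial U(l)\subset K$. For $k\in I$, Step 4 gives $\theta=g(|k\,\cdot\,|)$. So $I$ is $2D$-separated, hence finite.

Let $k\in\partial U(l)$. If $l'\in K'\cap U(l)$, then all flags at $l'$ end in $I$, so there are finitely many of them. A flag from $k$ into $U(l)$ ends at such a point $l'$, and it extends to a geodesic of length $2D<\pi$ ending in $I$. So there are finitely many such flags. Since $l\in U(l')$, there are finitely many flags at $l$. By the lune lemma, only finitely many flags at $k$ lead to $l$. So there is an integer $N$ exceeding the number of flags at every point of $I$.

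Suppose that some vertex has infinitely many flag directions. Then, for some $\eps>0$, the set $C$ of vertices having $N$ flags with pairwise angles at least $\eps$ is nonempty. It is closed by the upper semicontinuity of angles, and it misses $I$.

Let $x\in C$ and $y\in S(x)$. As $x\notin I$, no flag at $x$ enters $U(y)$. So all of them extend to geodesics to $y$, and $y\in C$ by the lune lemma. Thus $C$ is opposite to itself, and $d(\cdot,C)\in\cA$. By Step 2, $C$ contains all vertices. This contradicts $I\neq\emptyset$.

So every vertex has finitely many flag directions. Two flags with the same initial direction extend to geodesics of length $\pi$ with a common endpoint, so they coincide. Recombining halves, we see that distinct flags have disjoint interiors. Finally, $L$ is covered by the zigzags of length $\pi$ issuing from one point of $I$, and hence by finitely many flags. Therefore $L$ is a finite bipartite graph with edges of length $\pi/m$. It is of the form (E2), with $K$ as the set of black vertices.
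\end{proof}

\end{document}
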